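# The ax+b-semigroup C\*-algebra determines the class group but not the number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the ring of integers of a number field $K$. We settle the rigidity problem for the semigroup C\*-algebra $C^*_\lambda(R\rtimes R^\times)$: two non-isomorphic fields of degree 7 have isomorphic algebras. On the other hand, for every number field the algebra determines the class group, together with the norm and class of each prime. For an infinite class of fields this is a complete invariant.

## 1. Introduction

Write $R^\times=R\setminus\{0\}$, write $R^*$ for the unit group, and let $\mathfrak T_K=C^*_\lambda(R\rtimes R^\times)$ be the algebra of Cuntz, Deninger and Laca [CDL].

The basic question about a C\*-algebra attached to a number field is whether it determines the field. Kubota and Takeishi proved that the Bost–Connes algebra does [KT]. Bruce and Takeishi proved the same for $C_0(\mathbb A_{K,f})\rtimes K^*$ [BT]. The ring C\*-algebra, in contrast, is independent of $K$ [LL]. For $\mathfrak T_K$, whose study prompted the work on Bost–Connes algebras, the classification problem has remained open (see the last section of [L3]). The best previous results are these.

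- $\mathfrak T_K$ determines the zeta function of $K$, and hence determines $K$ when $K/\mathbb Q$ is Galois. Li [L1] proved this given the number of roots of unity, and Bruce and Li [BL] removed that hypothesis.
- $\mathfrak T_K$ *together with its Cartan subalgebra* determines the class group [L2].
- For the congruence monoids defined below, the algebra determines the associated class field up to Kronecker equivalence. Under Galois hypotheses it also determines the generalized class group [BL].

**Theorem A.** *Let $K=\mathbb Q(\alpha)$ and $L=\mathbb Q(\beta)$, where $\alpha$ and $\beta$ are roots of*
$$f=X^7-X^6-3X^5+X^4+4X^3-X^2-X+1,$$
$$g=X^7-2X^6-X^5+4X^4-3X^2-X+1,$$
*respectively. Then $K\not\cong L$, but $\mathfrak T_K\cong\mathfrak T_L$.*

We state our positive result for the more general algebras of [Br]. Fix a modulus $\mathfrak m$ and a group of residues modulo $\mathfrak m$, including signs at the real places dividing $\mathfrak m$. The *congruence monoid* $\Pi$ consists of the elements of $R^\times$ prime to $\mathfrak m$ with residue in that group. Put $\mathfrak T(\Pi)=C^*_\lambda(R\rtimes\Pi)$. We write

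- $\mathcal P$ for the set of primes not dividing $\mathfrak m$;
- $I$ and $J$ for the monoid and the group of ideals generated by $\mathcal P$;
- $\Gamma$ for the group of fractions of $\Pi$;
- $C=J/\{(x):x\in\Gamma\}$ for the generalized class group.

For trivial $\mathfrak m$ we recover $\mathfrak T_K$ and the class group.

The minimal nonzero primitive ideals of $\mathfrak T(\Pi)$ are indexed by $\mathcal P$. So a stable isomorphism between $\mathfrak T(\Pi)$ and $\mathfrak T(\Pi')$ induces a bijection $\chi:\mathcal P\to\mathcal P'$. Call a bijection *admissible* if it preserves norms and $[\mathfrak p]\mapsto[\chi\mathfrak p]$ defines an isomorphism $C\to C'$.

**Theorem B.** *For arbitrary congruence monoids in arbitrary number fields, the bijection induced by a stable isomorphism is admissible.*

In particular, $\mathfrak T_K$ alone determines the class group, the partial zeta functions, and the zeta function of the Hilbert class field.

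Say that $K$ has *enough units* if

1. its degree $n$ is odd and greater than 1;
2. the prime 2 is inert and $R^*\to(R/2R)^*$ is onto;
3. the coinvariants $(\bigwedge^q_{\mathbb Z}R)_{R^*}$ vanish for all even $q$ with $0<q<n$.

**Theorem C.** *If $K$ and $L$ have enough units, every admissible bijection between their primes is induced by an isomorphism $\mathfrak T_K\to\mathfrak T_L$. Hence $\mathfrak T_K\cong\mathfrak T_L$ if and only if an admissible bijection exists.*

Infinitely many fields have enough units (§7). We do not claim Theorem C without this hypothesis.

A single congruence condition restores rigidity.

**Corollary D.** *Every number field $K$ has a congruence monoid $\Pi$ with the following property. If $\mathfrak T(\Pi)$ is stably isomorphic to $\mathfrak T(\Pi')$ for a congruence monoid $\Pi'$ in any number field $L$, then $K\cong L$.*

As in [L1, KT], we work with the K-theory of ideals. We show that it is governed by one K-theory spectrum, on which $I$ acts by transfer maps. The growth of these maps gives Theorem B. When $K$ has enough units we compute the spectrum with its action, and Kirchberg's classification theorem gives Theorem C. Using a rational computation to kill integral differentials is an idea also found in [BKT].

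## 2. Results we use

Put $Q=\Pi^{-1}R$ and $G=Q\rtimes\Gamma$, a solvable group of affine maps. Let $Y$ be the $G$-set of cosets $x+\mathfrak a$ with $x\in Q$ and $\mathfrak a\in J$. For $\mathfrak b\in I$, the map
$$\pi_{\mathfrak b}:Y\to Y,\qquad x+\mathfrak{ab}\mapsto x+\mathfrak a,$$
is $G$-equivariant and $N\mathfrak b$-to-one.

**(T1) Structure of $\mathfrak T=\mathfrak T(\Pi)$** [CDL, CEL1, EL, Br]. Let $D$ be the universal C\*-algebra generated by projections $e_y$, $y\in Y$, with $e_ye_z=e_{y\cap z}$ and $e_\emptyset=0$. The $e_y$ are linearly independent. The algebra $\mathfrak T$ is the full corner $e_RAe_R$ of $A=D\rtimes G$.

Let $D^{\mathfrak p}$ be the ideal of $D$ generated by the projections
$$e_y^{\mathfrak p}=e_y-\sum_{\pi_{\mathfrak p}z=y}e_z .$$
For finite $F\subset\mathcal P$ put
$$D_F=D\Big/\sum_{\mathfrak p\in F}D^{\mathfrak p},\qquad A^F=\bigcap_{\mathfrak p\in F}D^{\mathfrak p}\rtimes G,\qquad A^\emptyset=A .$$
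Then $\operatorname{Prim}A=2^{\mathcal P}$. The sets $O_F=\{S:S\cap F=\emptyset\}$ form a basis of its topology and correspond to the ideals $A^F$. The $A^{\{\mathfrak p\}}$ are the minimal nonzero primitive ideals.

The algebra $\mathfrak T$ is separable, nuclear and $\mathcal O_\infty$-stable [BL, Theorem 3.1]. Every ideal of $A$ is the crossed product of an ideal of $D$ by $G$, so it satisfies the UCT [Tu].

**(T2) Spectra** [BEL]. For a countable group, the equivariant Kasparov category is the homotopy category of a stable ∞-category $\mathrm{KK}^G$. The latter is a localization of the category of separable $G$-algebras, and restriction and crossed products induce exact functors on it.

We write $\mathbf K(B)$ for the K-theory spectrum of $B$, a $KU$-module. A $KU$-module with an action of a monoid $H$ is the same as a $KU[H]$-module. Homotopy orbits are denoted $(-)_{hH}$. If $H$ is $\mathbb N^k$ or $\mathbb Z^k$ with generators $t_i$, they are the iterated cofibre of the maps $1-t_i$.

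**(T3) Baum–Connes** [HK, MN]. For an amenable group $G$, the category $\mathrm{KK}^G$ is generated, as a localizing subcategory, by algebras induced from finite subgroups. A morphism that induces isomorphisms on $\mathrm K_*(-\rtimes\Delta)$ for all finite $\Delta\le G$ also does so on $\mathrm K_*(-\rtimes G)$.

**(T4) The Chern character** (Raven; see [DW, Theorem 2.19] and [BKT]). For amenable $G$ and a countable $G$-set $Y$,
$$\mathrm K_*(c_0(Y)\rtimes G)\otimes\mathbb C\;\cong\;\bigoplus_{(\gamma)}H_*\big(Z_G(\gamma);\mathbb C[Y^\gamma]\big).$$
The sum runs over conjugacy classes of elements of finite order, and degrees are taken modulo 2. The isomorphism is natural for pullback along finite-to-one $G$-maps.

## 3. The transfer spectrum

The pullbacks $t_{\mathfrak b}=\pi_{\mathfrak b}^*$ give an action of $I$ on $c_0(Y)$ by $G$-equivariant endomorphisms. Hence
$$\mathcal K=\mathbf K(c_0(Y)\rtimes G)$$
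is a $KU[I]$-module. Let $I_F\subset I$ be the submonoid generated by $F$.

**Proposition 3.1.** *There are equivalences $\mathcal K_{hI_F}\simeq\mathbf K(D_F\rtimes G)$, natural in the finite set $F$. For $F=\emptyset$, the class $[\delta_R]$ corresponds to $[e_R]$.*

*Proof.* Let $\mathcal E$ be the category whose objects are the finite sets $F$, and whose morphisms $F\to F'$, for $F\subset F'$, are the elements of $I_{F'}$. Let $\mathbb K$ be the compact operators on $\ell^2(J)\oplus\mathbb C$. The monoid $G\times I$ acts on $\mathbb K$ through translation of $J$. Consider the $G$-homomorphisms
$$c_0(Y)\longrightarrow\mathbb K\otimes D_F\longleftarrow D_F .$$
The first sends $\delta_{x+\mathfrak a}$ to $E_{\mathfrak a\mathfrak a}\otimes e_{x+\mathfrak a}$, where $E_{\mathfrak a\mathfrak a}$ is a matrix unit. The second is the corner embedding at $\mathbb C$.

Let $I_F$ act by $t$ on the left, on $\mathbb K$ in the middle, and trivially on the right. Since $e_y^{\mathfrak p}=0$ in $D_F$ for $\mathfrak p\in F$, both arrows are natural transformations of functors on $\mathcal E$. The second is invertible in $\mathrm{KK}^G$. Left Kan extension along the cocartesian fibration from $\mathcal E$ to the poset of finite sets now gives morphisms
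$$c_0(Y)_{hI_F}\to D_F$$
in $\mathrm{KK}^G$, natural in $F$. The colimits involved are finite. By (T3), it suffices to show that these morphisms induce isomorphisms on $\mathrm K_*(-\rtimes\Delta)$ for finite $\Delta\le G$.

Such a $\Delta$ acts trivially on $J$, and its crossed products with $c_0(Y)$, $D$, $D^{\mathfrak p}$ and $D_F$ are AF. Put
$$V=\mathrm K_0^\Delta(c_0(Y))=\bigoplus_{y\in Y/\Delta}\operatorname{Rep}(\Delta_y).$$
We use an observation of [CEL2]. Let a commutative algebra $D'$ be densely spanned by a linearly independent, $\Delta$-equivariant family of projections $(e'_y)_{y\in Y}$ that is closed under nonzero products. Send $\sigma\in\operatorname{Rep}(\Delta_y)$ to the class induced from $e'_y\otimes\sigma$. This is an isomorphism $V\to \mathrm K_0^\Delta(D')$, because it is unitriangular on each finite invariant subfamily closed under nonzero products.

This applies to $(e_y)$ in $D$. It also applies to $(e^{\mathfrak p}_y)$ in $D^{\mathfrak p}$. Indeed, let $y$ and $z$ be cosets of $\mathfrak a$ and $\mathfrak b$. By the Chinese remainder theorem, $e_y^{\mathfrak p}e_z$ equals $e^{\mathfrak p}_{y\cap z}$ if $v_{\mathfrak p}(\mathfrak b)\le v_{\mathfrak p}(\mathfrak a)$, and is zero otherwise. Under these isomorphisms, $D^{\mathfrak p}\subset D$ induces $1-t_{\mathfrak p}$. Therefore
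$$\mathrm K_0^\Delta(D_F)=V\Big/\sum_{\mathfrak p\in F}(1-t_{\mathfrak p})V .$$

The group $V$ is graded by $J$, and $t_{\mathfrak p}$ has degree $\mathfrak p$. The displayed quotient is graded by $J/\langle F\rangle$, so $1-t_{\mathfrak q}$ is injective on it for $\mathfrak q\notin F$. Thus the $1-t_{\mathfrak p}$ form a regular sequence on $V$. Their iterated cofibre therefore has the same $\mathrm K_0^\Delta$ as $D_F$, and has zero $\mathrm K_1^\Delta$. ∎

**Corollary 3.2.** *The diagram of $KU$-modules $F\mapsto\mathbf K(A^F)$ is determined functorially by the $KU[I]$-module $\mathcal K$. Each $\mathrm K_*(A^F)$ is identified with $\pi_*\mathcal K$, and for $\mathfrak p\notin F$ the inclusion $A^{F\cup\{\mathfrak p\}}\subset A^F$ induces $1-t_{\mathfrak p}$.*

*Proof.* By distributivity of ideals and Mayer–Vietoris, $\mathbf K(A^F)$ is naturally the fibre of
$$\mathbf K(A)\to\lim_{\emptyset\ne F'\subset F}\mathbf K(D_{F'}\rtimes G).$$
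The cube $F'\mapsto\mathcal K_{hI_{F'}}$ is obtained by tensoring $\mathcal K$, over $KU[I_F]$, with the external tensor product of the arrows $KU[t_{\mathfrak p}]\to KU$, $t_{\mathfrak p}\mapsto1$. The fibre of each arrow is $1-t_{\mathfrak p}:KU[t_{\mathfrak p}]\to KU[t_{\mathfrak p}]$. ∎

## 4. Recovering norms and ideal classes

Let $\Lambda$ be $\pi_0\mathcal K\oplus\pi_1\mathcal K$ modulo torsion, and put $V=\Lambda\otimes\mathbb Q$. The group $G$ has finitely many orbits on $Y$. Each stabilizer has the form $(\mathbb Z^n\rtimes\text{finite})\rtimes\mathbb Z^r$, where $n=[K:\mathbb Q]$. So $\Lambda$ is finitely generated, by Pimsner–Voiculescu. Let $w$ be the number of roots of unity in $K$.

**Lemma 4.1.** *There is an $I$-invariant decomposition $V=V_{\rm top}\oplus V_{\rm low}$ with the following properties.*

(a) *On $V_{\rm top}$ we have $t_{\mathfrak b}=N\mathfrak b\cdot[\mathfrak b]$, for an action of $C$ that is a nonzero multiple of the regular representation.*

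(b) *On $V_{\rm low}$ we have $\|t_{\mathfrak p}\|=o(N\mathfrak p)$.*

(c) *Let $\mathfrak q\nmid w$, and let $F$ be finite. Then $V_{\rm low}=\ker(1-t_{\mathfrak q})+\sum_{\mathfrak p\notin F}(1-t_{\mathfrak p})V_{\rm low}$.*

*Proof.* We examine the summands in (T4).

*The summands with $\gamma\ne1$.* Such a $\gamma$ is multiplication by a root of unity $\zeta\neq1$ about a fixed point $x_0\in K$. Let $x\in\Pi$ with $x\equiv1 \bmod w$. Since $1-\zeta$ divides $w$, the map $\gamma_x(z)=x_0+x(z-x_0)$ lies in $Z_G(\gamma)$.

If $y=z+\mathfrak a$ is fixed by $\gamma$, then $(1-\zeta)(z-x_0)\in\mathfrak a$, so $\gamma_xy\subset y$. Thus $\pi_{(x)}=\gamma_x^{-1}$ on $Y^\gamma$, and $t_{(x)}$ acts trivially on this summand. Ideals prime to $w$ therefore act on it through a ray class group.

*The summand with $\gamma=1$.* The maps
$$H_q(\mathfrak a;\mathbb C)\to H_q(Q;\mathbb C)=\textstyle\bigwedge^q(K\otimes\mathbb C)$$
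are isomorphisms. Hence the map $\mathbb C[Y]\to\mathbb C[J]$, $x+\mathfrak a\mapsto\mathfrak a$, induces an isomorphism on homology. It carries $t_{\mathfrak b}$ to $N\mathfrak b$ times translation by $\mathfrak b$. Row $q$ of the Hochschild–Serre spectral sequence is
$$\bigoplus_{|\Sigma|=q}H_*\big(\Gamma;\mathbb C[J]\otimes\sigma_\Sigma\big),$$
where $\Sigma$ is a set of embeddings $K\to\mathbb C$ and $\sigma_\Sigma$ is their product. For $x\in\Pi$, the operator $t_{(x)}$ acts on the $\Sigma$-summand by the scalar $|Nx|\,\sigma_\Sigma(x)^{-1}$. Since $C$ is finite, $I$ acts diagonalizably on this summand.

Let $\psi$ be an eigencharacter. By the unit theorem, an element $x\in\Gamma$ can be multiplied by a unit in $\Pi$ so that all its conjugates have absolute value comparable to $|Nx|^{1/n}$. So the homomorphism $\mathfrak b\mapsto|\psi(\mathfrak b)|\,N\mathfrak b^{q/n-1}$ is bounded on $J$, and hence trivial:
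$$|\psi(\mathfrak b)|=N\mathfrak b^{1-q/n}.$$
For $q=n$ we have $\psi((x))=\operatorname{sgn}Nx$, so $\psi$ is a ray class character.

*The decomposition.* Take an integer $k>1$ with $k\equiv1\bmod w\mathfrak m$. Then $t_{(k)}$ acts by $k^{n-q}$ on row $q$, and by 1 on the summands with $\gamma\ne1$. So the spectral sequence degenerates and its filtration splits $I$-equivariantly. Let $V_{\rm top}$ be the $k^n$-eigenspace of $t_{(k)}$, and let $V_{\rm low}$ be the sum of the other eigenspaces.

Row 0 is $\mathbb C[C]\otimes H_*(\Pi\cap R^*;\mathbb C)$, which gives (a). The descriptions of the other summands give (b).

For (c), note that the $t_{\mathfrak p}$ with $\mathfrak p\nmid w$ are simultaneously diagonalizable over $\mathbb C$. An eigencharacter equal to 1 at almost all primes is a ray class character, so it also equals 1 at $\mathfrak q$. Finally, $\ker(1-t_{\mathfrak q})\subset V_{\rm low}$ by (a). ∎

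**Proof of Theorem B.** Identify $\mathcal P$ with $\mathcal P'$ by $\chi$, and mark the objects belonging to $\Pi'$ with a prime. For a given $\mathfrak p$, write $N,N'$ for its two norms and $c,c'$ for its two classes.

Fix $\mathfrak q$ dividing neither $w$ nor $w'$. Apply Corollary 3.2 to $A^{\{\mathfrak p,\mathfrak q\}}\subset A^{\{\mathfrak q\}}\subset A$. The stable isomorphism, restricted to $A^{\{\mathfrak q\}}$, identifies $\Lambda$ with $\Lambda'$ in such a way that
$$\ker(1-t_{\mathfrak q})=\ker(1-t'_{\mathfrak q})\ \text{ in }V,\qquad 
\Lambda_{\mathfrak p}:=(1-t_{\mathfrak p})\Lambda=(1-t'_{\mathfrak p})\Lambda\quad(\mathfrak p\ne\mathfrak q).$$

*Step 1: $V_{\rm low}=V'_{\rm low}$.* By (a), there is $\epsilon>0$, independent of $\mathfrak p$, such that every vector of $\Lambda_{\mathfrak p}$ outside $V_{\rm low}$ has length at least $\epsilon N$. The same holds for $V'_{\rm low}$ and $N'$. But $\Lambda_{\mathfrak p}$ is generated by vectors of length $O(N')$, so $N=O(N')$.

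By (b), the space $(1-t_{\mathfrak p})V_{\rm low}$ is spanned by vectors of $\Lambda_{\mathfrak p}$ of length $o(N')$. It therefore lies in $V'_{\rm low}$ for almost all $\mathfrak p$. Now (c) gives $V_{\rm low}\subset V'_{\rm low}$, and symmetry gives equality.

*Step 2: norms.* Let $\bar\Lambda$ be the image of $\Lambda$ in $V/V_{\rm low}$, and let $d$ be its rank. Each class contains ideals of coprime norms, so $C$ and $C'$ preserve $\bar\Lambda$. For $\mathfrak p\ne\mathfrak q$ we have
$$(1-Nc)\bar\Lambda=(1-N'c')\bar\Lambda.\tag{1}$$
If $c$ has order $o$, the left side has index $(N^o-1)^{d/o}$. The $d$-th root of this index lies in $[N-1,N)$. Hence $N=N'$.

*Step 3: classes of almost all primes.* By (1), the operator
$$(1-Nc')^{-1}(1-Nc)-c'^{-1}c=(1-Nc')^{-1}(1-c'^{-1}c)\tag{2}$$
preserves $\bar\Lambda$. Its norm is $O(1/N)$, so it vanishes for almost all $\mathfrak p$. For those primes $c=c'$ in $GL(\bar\Lambda)$. Both groups act faithfully, and every class contains infinitely many primes. So $C=C'$ as subgroups of $GL(\bar\Lambda)$.

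*Step 4: the remaining primes.* Suppose $c\ne c'$ for some $\mathfrak p\neq\mathfrak q$. Choose a character $\psi$ of $C$, of order a power of a prime $\ell$, such that $a=\psi(c)$ and $b=\psi(c')$ differ. By symmetry we may assume $b\ne1$. The eigenvalues of (2) are algebraic integers, so $1-Nb$ divides $a-b$.

All conjugates of $1-Nb$ have absolute value greater than $N-1$, while those of $a-b$ have absolute value at most 2. This forces $N=2$. Now $1-2b$ is coprime to $\ell$, and $a-b$ divides $\ell$. So $1-2b$ is a unit. This is impossible, since all its conjugates have absolute value greater than 1.

This proves the theorem away from $\mathfrak q$. The isomorphism $C\to C'$ is determined by almost all primes, so a second choice of $\mathfrak q$ completes the proof. ∎

**Proof of Corollary D.** By [CdS, Theorem 10.1], $K$ has a ray class character $\psi$ whose $L$-series is not that of any ray class character of a non-isomorphic field. Let $\mathfrak m$ be its conductor, and let $\Pi=\{x\in R^\times:x\equiv1\bmod\mathfrak m\}$.

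Theorem B gives a character $\psi'$ of $L$ with the same Euler factors at almost all rational primes. By Chebotarev's theorem, $\psi$ and $\psi'$ induce the same representation of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$. So their $L$-series agree. ∎

## 5. From spectra to isomorphisms

**Proposition 5.1.** *Identify $\mathcal P$ with $\mathcal P'$ by a bijection $\chi$. Suppose there is an equivalence of $KU[I]$-modules $\mathcal K\simeq\mathcal K'$ taking $[\delta_R]$ to $[\delta_{R'}]$. Then $\chi$ is induced by an isomorphism $\mathfrak T\cong\mathfrak T'$.*

*Proof.* Put $X=2^{\mathcal P}$. Corollary 3.2 gives an equivalence $\eta$ between the diagrams $F\mapsto\mathbf K(\mathfrak T(O_F))$ and $F\mapsto\mathbf K(\mathfrak T'(O_F))$ that preserves the class of the unit. We lift $\eta$ to the ideal-related E-theory of Dadarlat and Meyer [DM].

Exhaust $\mathcal P$ by finite sets $F_1\subset F_2\subset\cdots$, and put $X_k=2^{F_k}$. For an algebra $B$ over $X_k$, let $\Phi_k(B)$ be the diagram $(\mathbf K(B(O_F)))_{F\subset F_k}$. This construction is homotopy invariant and stable, takes extensions to fibre sequences, and preserves countable sums. By the universal property of $E(X_k)$, it gives an exact functor from $E(X_k)$ to the homotopy category of such diagrams.

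Let $\mathbb C_F$ be $\mathbb C$ placed at the point $F_k\setminus F$, whose smallest open neighbourhood is $O_F$. Then $\Phi_k(\mathbb C_F)$ is the free diagram on $KU$ at $F$. Hence
$$E_*(X_k;\mathbb C_F,B)=\mathrm K_*(B(O_F))=[\Phi_k\mathbb C_F,\Phi_kB]_* .$$
So $\Phi_k$ is fully faithful on the localizing subcategory generated by the $\mathbb C_F$ (compare [Be]). That subcategory contains $\mathfrak T$ and $\mathfrak T'$, because all their ideals satisfy the UCT [DM].

Thus $\eta$ determines a compatible sequence of elements of the groups $E(X_k;\mathfrak T,\mathfrak T')$. The approximation theorem of [DM] says that
$$E(X;\mathfrak T,\mathfrak T')\to\varprojlim_k E(X_k;\mathfrak T,\mathfrak T')$$
is onto. Choose a lift $\xi$. It induces isomorphisms on K-theory over each $O_F$. By Mayer–Vietoris and continuity, it does so over every open set. By the UCT, $\xi$ is an E-equivalence on every ideal, and this implies that $\xi$ is invertible in $E(X)$ [DM].

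For separable nuclear algebras with primitive ideal space $X$, the groups $E(X;-,-)$ and $KK(X;-,-)$ agree naturally [G1]. Kirchberg's theorem [G2, Theorem G] says that a $KK(X)$-equivalence between unital $\mathcal O_\infty$-stable algebras of this kind lifts to an isomorphism over $X$ if it preserves the class of the unit. Apply it to $\xi$. ∎

## 6. Computing the transfer spectrum

### 6.1 Three general lemmas

**Lemma 6.1.**

(a) *Let a countable amenable group $G_0\rtimes U$ act on a separable algebra $B$, commuting with an action of $I$. The inclusion $B\subset B\rtimes G_0$ induces a $(U\times I)$-equivariant map $\mathbf K(B)_{hG_0}\to\mathbf K(B\rtimes G_0)$. It is an equivalence if $G_0$ is free abelian.*

(b) *For countable sets $Z$ there is an equivalence $\mathbf K(c_0(Z))_{\mathbb Q}\simeq KU\otimes\mathbb Q[Z]$, natural for pullback along finite-to-one maps.*

*Proof.* (a) Write $\lambda_\gamma$ for the canonical unitaries. Let $\gamma u\in G_0\rtimes U$ act on $M_2(B\rtimes G_0)$ by $\operatorname{Ad}(\operatorname{diag}(\lambda_\gamma,1))\circ u$. The inclusion of $B$ in the upper corner is equivariant. The inclusion of the lower corner $B\rtimes G_0$, on which $G_0$ acts trivially, is an equivariant K-equivalence. This gives the map.

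Forgetting $U$ and $I$, we have a natural transformation between exact functors on $\mathrm{KK}^{G_0}$ that preserve countable sums. It is an equivalence on algebras of the form $c_0(G_0)\otimes B'$. For free abelian $G_0$ these generate, by (T3).

(b) On finite sets, both functors turn disjoint unions into products and have the same value at a point, so they are naturally equivalent. Continuity extends the equivalence to metrizable profinite sets, with locally constant functions on the right. Apply this to the one-point compactification of $Z$ and take the fibre of evaluation at infinity. ∎

Let $H$ be a commutative monoid. Call a $KU[H]$-module $\mathcal M$ *rationally formal* if $\mathcal M_{\mathbb Q}\simeq KU\otimes V$ for an ordinary $\mathbb Q[H]$-module $V$.

**Lemma 6.2.** *Let $\mathcal Z$ and $\mathcal M$ be rationally formal $KU[H]$-modules with $\pi_1=0$. Put $Z=\pi_0\mathcal Z$ and $M=\pi_0\mathcal M$. Suppose that*
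$$\operatorname{Ext}^*_{\mathbb Z[H]}(Z,M)\to\operatorname{Ext}^*_{\mathbb Z[H]}(Z,M_{\mathbb Q})$$
*is injective. Then every $\mathbb Z[H]$-linear map $Z\to M$ is induced by a map $\mathcal Z\to\mathcal M$.*

*Proof.* Use the universal coefficient spectral sequence for maps out of $\mathcal Z$ [EKMM, IV.4.1]. It is conditionally convergent and natural in the target, and its $E_2$-term consists of these Ext groups.

For the target $\mathcal M_{\mathbb Q}$, formality identifies it with the product over $j$ of the spectral sequences for $\operatorname{RHom}_{\mathbb Q[H]}(Z_{\mathbb Q},M_{\mathbb Q}[2j])$. Each of these has one row, so all differentials vanish. By injectivity and induction on the page, they also vanish for the target $\mathcal M$. A conditionally convergent spectral sequence of this type that degenerates converges strongly [Bo, Theorem 7.1]. So the edge map to $\operatorname{Hom}(Z,M)$ is onto. ∎

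**Lemma 6.3.** *Let $S$ be a commutative ring, $C$ a finite abelian group, and $T$ an $S$-module without $\mathbb Z$-torsion. Let $x$ be a countable family generating the augmentation ideal of $S[C]$. Then the map of Koszul cohomology groups $H^*(x;T[C])\to H^*(x;T_{\mathbb Q}[C])$ is injective.*

*Proof.* Let $y=(c-1)_{c\in C}$. The families $x$ and $y$ generate the same ideal. So changes of basis identify the Koszul complex of $(x,y)$ with those of $(x,0)$ and $(0,y)$. Hence $H^*(x;-)$ is a natural direct summand of a product of shifted copies of $H^*(y;-)$. By Shapiro's lemma,
$$H^*(y;T[C])=H^*(\mathbb Z^C;T[C])=H^*\big(\ker(\mathbb Z^C\to C);T\big).$$
This is naturally a finite sum of copies of $T$. ∎

### 6.2 Splitting off the units

From now on $\Pi=R^\times$ and $K$ has enough units. Put $\mu=\{\pm1\}$, $\mathbb F=R/2R$ and $m=2^n-1$. As $n$ is odd, $K^*$ is the product of $\mu$ and the group of elements of positive norm. Let $U\cong\mathbb Z^r$ be the group of units of norm 1. Define
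$$\rho:K^*\to\mathbb F^*,\qquad\rho(x)=2^{-v_2(x)}x\bmod2 .$$

Since $\rho(U)=\mathbb F^*$, we can choose a basis $u_1,\dots,u_r$ of $U$ such that $\rho(u_1)$ generates $\mathbb F^*$ and $\rho(u_i)=1$ for $i>1$. The group of principal ideals is free, so we can also choose a decomposition $K^*=\mu\times U\times P$ with $\rho(P)=1$. Put
$$G_0=K\rtimes(\mu\times P),\qquad B=c_0(Y)\rtimes G_0,\qquad\mathcal M=\mathbf K(B),\qquad M=\pi_0\mathcal M .$$
Let $s$ be the automorphism of $B$ dual to the character $G_0\to\mu$. Then $B$ carries an action of
$$H=\langle s\rangle\times H_0,\qquad H_0=U\times I .$$
Lemma 6.1(a) gives an equivalence of $KU[I]$-modules
$$\mathcal K\simeq\mathcal M_{hU}.\tag{3}$$

Call a $U$-module *negligible* if it is killed by an element of $\mathbb Z[U]$ of augmentation 1. Such a module has zero $U$-homology in all degrees.

The algebra $B$ is Morita equivalent to $\bigoplus_{[\mathfrak a]\in C}C^*(\mathfrak a\rtimes\mu)$. For each summand, $\mathrm K_1=0$ and $\mathrm K_0$ is free of finite rank [DL]. We now name some classes in $M$.

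A point of $Y^\mu$ has the form $y=x/2+\mathfrak a$ with $x\in\mathfrak a$. Assign to it the pair
$$(c,a)=\big([\mathfrak a],\ 2^{-v_2(\mathfrak a)}x\bmod 2\big).$$
This identifies $Y^\mu/P$ with $C\times\mathbb F$. Define
$$p_{c,a}=\big[\delta_y(1+\lambda_{-1})/2\big],\qquad \varepsilon_c=[\delta_y]=(1+s)p_{c,a},\qquad d_{c,a}=(1-s)p_{c,a}.$$

After inverting 2, the module $M$ splits into the eigenspaces of $s$.

- The $+1$ part is $\bigoplus_{[\mathfrak a]}\mathrm K_0(C^*\mathfrak a)[\tfrac12]^\mu=\bigoplus_{[\mathfrak a]}\bigwedge^{\rm even}\mathfrak a[\tfrac12]$. The $\varepsilon_c$ span exterior degree 0.
- The $-1$ part has basis $(d_{c,a})$. Indeed, by the localization theorem [Se], its $\mathfrak a$-component consists of the functions on the 2-torsion points of the dual torus $\hat{\mathfrak a}$. The $d_{c,a}$ correspond to twice the characters of this finite 2-group.

A unit $u\in U$ acts by $up_{c,a}=p_{c,\rho(u)a}$. To compute $t_{\mathfrak p}p_{c,a}$, split $\pi_{\mathfrak p}^{-1}(y)$ into $\mu$-orbits. Each free orbit contributes one class $\varepsilon_{c[\mathfrak p]}$. For $\mathfrak p\ne(2)$ there is exactly one fixed point, and it has the same label $a$. For $\mathfrak p=(2)$, no point is fixed if $a\ne0$, and every point is fixed if $a=0$. Put
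$$S=\mathbb Z[s]/(s^2-1),\qquad\tau_{\mathfrak p}=\lceil N\mathfrak p/2\rceil+\lfloor N\mathfrak p/2\rfloor\, s\in S .$$
Writing $t_2=t_{(2)}$, we obtain
$$t_{\mathfrak p}p_{c,a}=\tau_{\mathfrak p}\,p_{c[\mathfrak p],a}\quad\text{if }\mathfrak p\ne(2)\text{ or }a\ne0,\qquad\quad t_2p_{c,0}=\sum_a p_{c,a}.\tag{4}$$

These formulas give two $H$-submodules of $M$. Below, $H$ acts on $\mathbb Z[C]$ through $I\to C$, and diagonally on tensor products.

- Let $M'$ be spanned by the $\varepsilon_c$ and the $p_{c,a}$ with $a\ne0$. Then $M'=M_0\otimes\mathbb Z[C]$, where $M_0$ has basis $\varepsilon$, $(p_a)_{a\ne0}$, and $t_{\mathfrak p}$ acts on $M_0$ by $\tau_{\mathfrak p}$.
- Put $d_c=\sum_ad_{c,a}$ and $M''=M\cap\sum_c\mathbb Qd_c$. By (4), $t_{\mathfrak p}d_c=d_{c[\mathfrak p]}$ for every $\mathfrak p$. So $M''\cong\mathbb Z[C]$ as an $H_0$-module, and $s=-1$ on $M''$.

**Lemma 6.4.** *The module $W=M/(M'\oplus M'')$ is negligible.*

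*Proof.* By Nakayama's lemma, it suffices to show $W_{\mathfrak n}=0$ for each maximal ideal $\mathfrak n=(\ell,u_1-1,\dots,u_r-1)$ of $\mathbb Z[U]$. We have
$$W[\tfrac12]=\bigoplus_{[\mathfrak a]}\ \bigoplus_{q>0\text{ even}}\textstyle\bigwedge^q\mathfrak a[\tfrac12].\tag{5}$$
Since $\mathfrak a/\ell\mathfrak a\cong R/\ell R$, condition 3 gives $(\bigwedge^q\mathfrak a)_{\mathfrak n}=0$ for these $q$. Hence $W_{\mathfrak n}[\frac12]=0$. This settles odd $\ell$.

Let $\ell=2$. Then $1+u_1+\dots+u_1^{m-1}\notin\mathfrak n$, so $U$ acts trivially on $M'_{\mathfrak n}$. Thus $M'_{\mathfrak n}$ is spanned over $\mathbb Z_{(2)}$ by the $\varepsilon_c$ and $p_{c,1}$. The projections $\mathfrak a\rtimes\mu\to\mu$ induce a $U$-invariant map $M\to\bigoplus_c\mathrm K_0(C^*\mu)$ that takes these classes to a basis. So $M'_{\mathfrak n}$ is a direct summand of $M_{\mathfrak n}$. Also, $M''_{\mathfrak n}$ is saturated in $M_{\mathfrak n}$ by definition.

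By (4), the endomorphism
$$e=\frac{t_2(t_2-2^n)}{1-2^n}$$
of $M_{\mathfrak n}$ is zero on $M'_{\mathfrak n}$ and the identity on $M''_{\mathfrak n}$. Given $x\in M_{\mathfrak n}$, write $2^kx=x'+x''$ with $x'\in M'_{\mathfrak n}$ and $x''\in M''_{\mathfrak n}$. Then $2^kex=x''$ and $2^k(x-ex)=x'$. Saturation gives $ex\in M''_{\mathfrak n}$ and $x-ex\in M'_{\mathfrak n}$. ∎

Choose $\theta\in\mathbb Z[U]$ of augmentation 1 with $\theta W=0$, and let the subscript $\theta$ denote localization at $\theta$. Then
$$\pi_0\mathcal M_\theta=M'_\theta\oplus M'',\qquad\mathcal M_{hU}\simeq(\mathcal M_\theta)_{hU}.\tag{6}$$
The second statement holds because $\theta$ acts as the identity on $H_*(U;M)$.

**Lemma 6.5.** *The $KU[H]$-module $\mathcal M_\theta$ is rationally formal.*

*Proof.* Since $\mathbb Q[H]=\mathbb Q[H_0]\times\mathbb Q[H_0]$, we may treat the two eigenspaces of $s$ separately as $KU[H_0]$-modules.

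*The $+1$ part.* Lemma 6.1 gives an $H_0$-equivariant map
$$KU\otimes\mathbb Q[Y]_{hG_0}\to\mathcal M_{\mathbb Q}.$$
The homology of $\mathbb Q[Y]_{hG_0}$ is $\bigoplus_{[\mathfrak a]}\bigwedge^q\mathfrak a_{\mathbb Q}$ in even degree $q$, and zero in odd degree. By (5), $\theta$ kills it in positive degrees. After inverting $\theta$, the source is therefore $KU$ tensored with an ordinary module. That module maps isomorphically onto the span of the $\varepsilon_c$, which is the $+1$ part of $M_\theta\otimes\mathbb Q$.

*The $-1$ part.* Inclusion and restriction give $H$-equivariant homomorphisms
$$B\longleftarrow c_0(Y)\rtimes(\mu\times P)\longrightarrow\big(c_0(Y^\mu)\rtimes P\big)\otimes C^*\mu .$$
The stabilizers of $\mu\times P$ are $\mu$ on $Y^\mu$ and trivial elsewhere. So for each of the three algebras, the rational $-1$ part of K-theory has basis $(d_{c,a})$. Both maps are thus equivalences on that part. By Lemma 6.1, for the right-hand algebra this part is $KU\otimes\mathbb Q[Y^\mu/P]$. Inverting $\theta$ preserves formality. ∎

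### 6.3 The model

Define the monic polynomial
$$h(u)=1+u+\dots+u^{m-1}-\tfrac{m-1}{2}(1+s)u\ \in S[u].$$
Consider the following sequence in $\mathbb Z[H]$:
$$(u_1-1)h(u_1),\qquad u_i-1\quad(2\le i\le r),\qquad t_{\mathfrak p}-\tau_{\mathfrak p}\quad(\mathfrak p\in\mathcal P).\tag{7}$$
It is regular, because each term is a monic polynomial over $S$ in its own variable. Its quotient is the torsion-free ring $Z_0=S[u_1]/((u_1-1)h(u_1))$.

Let $\mathcal Z_0$ be the corresponding Koszul quotient of $KU[H]$, that is, the colimit of the tensor products of the cofibres of finitely many terms of (7). Then $\pi_0\mathcal Z_0=Z_0$ and $\pi_1\mathcal Z_0=0$. Rationally, $\mathcal Z_0$ is $KU$ tensored with the algebraic Koszul complex, so it is rationally formal. The same then holds for
$$\mathcal Z'=\mathcal Z_0\otimes_{KU}KU[C]\qquad\text{and}\qquad\mathcal Z''=KU[C].$$

**Proposition 6.6.** *There is an equivalence of $KU[I]$-modules $(\mathcal Z'\oplus\mathcal Z'')_{hU}\simeq\mathcal K$. It takes the image of $(1+s)\otimes1\in\pi_0\mathcal Z'$ to $[\delta_R]$.*

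*Proof.* **The algebraic maps.** The sequence (7) kills $M_0$, so $1\mapsto p_1$ defines a surjection $Z_0\to M_0$. Rationally it is an isomorphism on the part where $s=-1$. Its kernel is therefore killed by $h(u_1)|_{s=1}$. This element has augmentation $m-(m-1)=1$, so the kernel is negligible.

We obtain an $H$-linear surjection $\pi_0\mathcal Z'\to M'$ with negligible kernel. We also have an $H_0$-linear isomorphism $\pi_0\mathcal Z''\to M''$. We will realize both by maps into $\mathcal M_\theta$, using Lemma 6.2 over $H$ and over $H_0$ respectively.

Both summands of $\pi_0\mathcal M_\theta$ have the form $T[C]$ with $T$ torsion-free. Tensoring with $\mathbb Z[C]$ is an exact self-adjoint functor, and $\mathbb Z[C]\otimes\mathbb Z[C]\cong\mathbb Z[C]^{|C|}$. So for any module $Z$,
$$\operatorname{Ext}^*(Z\otimes\mathbb Z[C],T[C])\cong\operatorname{Ext}^*(Z,T[C])^{|C|},$$
naturally in $T$. It therefore suffices to check the hypothesis of Lemma 6.2 for $Z_0$ over $H$, and for the trivial module $\mathbb Z$ over $H_0$.

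**The first map.** The groups $\operatorname{Ext}^*_{\mathbb Z[H]}(Z_0,-)$ are the Koszul cohomology groups of (7). They vanish on $M''$, where $t_2-\tau_{(2)}$ acts as the identity.

On $M'_\theta=(M_0)_\theta[C]$, the terms of (7) act as zero or as $\tau_{\mathfrak p}([\mathfrak p]-1)\in S[C]$. For $\mathfrak p\ne(2)$, the element $\tau_{\mathfrak p}=a+bs$ divides $a^2-b^2=N\mathfrak p$. Each class contains two primes of odd coprime norms. So these elements generate the augmentation ideal of $S[C]$, and Lemma 6.3 applies.

**The second map.** The groups $\operatorname{Ext}^*_{\mathbb Z[H_0]}(\mathbb Z,-)$ are the Koszul cohomology groups of the elements $u_i-1$ and $t_{\mathfrak p}-1$. Lemma 6.3 applies directly to $M''$.

Since $t_2M'$ lies in the span of the $\varepsilon_c$, the module $M'$ is killed by $t_2(t_{(k)}-k^n)$ for every integer $k\ge1$. For $k=2$ and $k=m$, these elements have the coprime augmentations $-m$ and $1-m^n$. So the Ext groups of $M'_\theta$ vanish.

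**Conclusion.** We now have a map of $KU[H_0]$-modules $\mathcal Z'\oplus\mathcal Z''\to\mathcal M_\theta$. On $\pi_0$ it is a surjection onto $M'\oplus M''$ with negligible kernel, followed by localization at $\theta$. So it is an isomorphism on $U$-homology, and hence an equivalence on homotopy $U$-orbits. It sends $(1+s)\otimes1$ to $\varepsilon_1=[\delta_R]$. Now use (3) and (6). ∎

**Proof of Theorem C.** The module $(\mathcal Z'\oplus\mathcal Z'')_{hU}$ and its distinguished class are constructed from the integers $n$ and $r$, the norm function on $\mathcal P$, and the map $\mathcal P\to C$. An admissible bijection identifies the last two. It also gives $\zeta_K=\zeta_L$, so the fields have the same degree and signature [P], and hence the same $n$ and $r$. Apply Propositions 6.6 and 5.1. The converse is Theorem B. ∎

## 7. Proof of Theorem A

Both $f$ and $g$ are irreducible modulo 2. So $K$ and $L$ have degree 7, and 2 is inert in both. The polynomial $f$ is known from number field tables. We verify the properties we need directly.

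### The fields are not isomorphic and have the same zeta function

Multiplying out modulo $g(\beta)$ verifies the factorization
$$f=(X^3+a_2X^2+a_1X+a_0)(X^4+b_3X^3+b_2X^2+b_1X+b_0)$$
over $L$, where
$$\begin{aligned}
a_2&=-\beta^6+2\beta^5-2\beta^3+1, & b_3&=-1-a_2,\\
a_1&=\beta^2-\beta-1, & b_2&=-\beta^6+3\beta^5-\beta^4-4\beta^3+3\beta^2+\beta-1,\\
a_0&=(\beta-1)^{-1}, & b_1&=-\beta^4+3\beta^3-2\beta^2-2\beta+2,\\
&& b_0&=\beta-1 .
\end{aligned}$$
So the Galois group of $f$ has an orbit of length 7 on the three-element sets of roots, and $L$ is the fixed field of a stabilizer. This excludes the groups $A_7$ and $S_7$.

The polynomial $f$ changes sign on $(-1,0)$, $(1,\frac32)$ and $(\frac32,2)$. The squares of its roots have sum 7 and product 1. If all roots were real, the AM–GM inequality would force them all to be $\pm1$. So complex conjugation is nontrivial and fixes at least three roots. This excludes the solvable transitive groups of degree 7.

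The only remaining group is $GL_3(\mathbb F_2)$, acting on the points of the Fano plane, and the orbit of length 7 consists of the lines. The point and line stabilizers are not conjugate, but they have the same permutation character. Hence $K\not\cong L$ and $\zeta_K=\zeta_L$. In particular, the fields have the same discriminant, the same signature, and the same number of primes of each norm [P].

### Both class numbers are 1

The discriminant of $f$ is $1417^2=13^2\cdot109^2$, and there are at most two complex places. The common Minkowski bound is therefore less than $14.1/[R:\mathbb Z[\alpha]]$. If this index exceeded 1, it would be at least 13 and there would be nothing to prove. So assume $R=\mathbb Z[\alpha]$.

The polynomial $f$ has no root modulo 3 or 5, and exactly one root modulo each of 7, 11 and 13. An element of $GL_3(\mathbb F_2)$ without fixed points has order 7, so 3 is inert. Each field thus has exactly three primes of norm at most 14, and their norms are 7, 11 and 13.

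- In $K$, the elements $\alpha^2-2$, $\alpha-2$ and $2\alpha-1$ have absolute norms 7, 11 and 91.
- In $L$, the elements $2\beta-1$, $\beta^2+\beta-1$ and $\beta^3-\beta^2-1$ have absolute norms 7, 11 and 13.

So all these primes are principal.

### Both fields have enough units

We argue for $K$ and record the one change needed for $L$. The unit $\alpha$ generates $(R/2R)^*$, since this group has prime order 127. It remains to check condition 3.

Suppose it fails. Then for some prime $\ell$ and some $0<q<7$, the $R^*$-module $\bigwedge^q(R\otimes\bar{\mathbb F}_\ell)$ has a nonzero trivial quotient. Triangularize the action of $R$ on $R\otimes\bar{\mathbb F}_\ell$. The diagonal entries are ring homomorphisms $\sigma_1,\dots,\sigma_7:R\to\bar{\mathbb F}_\ell$ with $\prod_i(X-\sigma_i\alpha)=f$. For some set $\Sigma$ of $q$ indices,
$$\prod_{i\in\Sigma}\sigma_i(u)=1\qquad\text{for all }u\in R^*.\tag{8}$$

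If $\ell=2$, the $\sigma_i\alpha$ are $\xi,\xi^2,\xi^4,\dots,\xi^{64}$, where $\xi$ has order 127. No nonempty proper subproduct equals 1. So $\ell$ is odd.

For units of norm 1, equation (8) also holds for the complement of $\Sigma$. Restricting to those units, we may assume that $j=|\Sigma|$ is 1, 2 or 3. Let $\phi=\prod_{i\in\Sigma}(X-\sigma_i\alpha)$, a monic divisor of $f$ of degree $j$. We have
$$\big(f(-1),f(0),f(1)\big)=(-1,1,1),\qquad\big(g(-1),g(0),g(1)\big)=(1,1,-1).$$
For $a\in\{-1,0,1\}$, the element $f(a)(a-\alpha)$ is a unit of norm 1. So (8) gives
$$\phi(a)=f(a)^j\qquad(a=-1,0,1).$$

- If $j=1$, then $\phi(0)=1$ gives $\phi=X+1$. This contradicts $\phi(-1)=\pm1$.
- If $j=2$, the quadratic $\phi-1$ has three distinct roots, which is impossible.
- If $j=3$, interpolation gives $\phi=X^3-X^2+1$. The remainder of $f$ on division by $\phi$ is $3X^2+2X$, which is nonzero modulo every prime. For $g$, interpolation gives $\phi=X^3-X^2-2X+1$, and the remainder $X^2+2X-1$ is again nonzero modulo every prime.

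Each case is contradictory, so both fields have enough units.

Since $\zeta_K=\zeta_L$, there is a norm-preserving bijection between the primes of $K$ and $L$. It is admissible because both class groups are trivial. Theorem C gives $\mathfrak T_K\cong\mathfrak T_L$. ∎

**Remark.** The verification of conditions 1–3 applies unchanged to $f+2k(X^3-X)(X^3-X^2+1)$ for every $k\in\mathbb Z$. By Siegel's theorem, a number field contains only finitely many $\alpha$ such that $\alpha$ and $1-\alpha$ are both units. So infinitely many fields of degree 7 have enough units.

## References

[Be] R. Bentmann, *Homotopy-theoretic E-theory and n-order*, arXiv:1302.6924.

[BEL] U. Bunke, A. Engel, M. Land, *A stable ∞-category for equivariant KK-theory*, arXiv:2102.13372.

[BKT] C. Bruce, Y. Kubota, T. Takeishi, *Groupoid homology and K-theory for algebraic actions from number theory*, arXiv:2407.01952.

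[BL] C. Bruce, X. Li, *On K-theoretic invariants of semigroup C\*-algebras from actions of congruence monoids*, arXiv:1906.00445.

[Bo] J. M. Boardman, *Conditionally convergent spectral sequences*, Contemp. Math. 239 (1999).

[Br] C. Bruce, *C\*-algebras from actions of congruence monoids on rings of algebraic integers*, arXiv:1901.04075.

[BT] C. Bruce, T. Takeishi, *Constructing number field isomorphisms from \*-isomorphisms of certain crossed product C\*-algebras*, arXiv:2203.08690.

[CDL] J. Cuntz, C. Deninger, M. Laca, *C\*-algebras of Toeplitz type associated with algebraic number fields*, arXiv:1105.5352.

[CdS] G. Cornelissen, B. de Smit, X. Li, M. Marcolli, H. Smit, *Reconstructing global fields from Dirichlet L-series*, arXiv:1706.04515.

[CEL1] J. Cuntz, S. Echterhoff, X. Li, *On the K-theory of the C\*-algebra generated by the left regular representation of an Ore semigroup*, J. Eur. Math. Soc. 17 (2015).

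[CEL2] J. Cuntz, S. Echterhoff, X. Li, *On the K-theory of crossed products by automorphic semigroup actions*, arXiv:1205.5412.

[DL] J. Davis, W. Lück, *The topological K-theory of certain crystallographic groups*, J. Noncommut. Geom. 7 (2013).

[DM] M. Dadarlat, R. Meyer, *E-theory for C\*-algebras over topological spaces*, arXiv:0912.0283.

[DW] R. Deeley, R. Willett, *The rational HK-conjecture: transformation groupoids and a revised version*, arXiv:2402.06837.

[EKMM] A. Elmendorf, I. Kriz, M. Mandell, J. P. May, *Rings, Modules, and Algebras in Stable Homotopy Theory*, AMS, 1997.

[EL] S. Echterhoff, M. Laca, *The primitive ideal space of the C\*-algebra of the affine semigroup of algebraic integers*, arXiv:1201.5632.

[G1] J. Gabe, *Lifting theorems for completely positive maps*, arXiv:1508.00389.

[G2] J. Gabe, *Classification of $\mathcal O_\infty$-stable C\*-algebras*, arXiv:1910.06504.

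[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[KT] Y. Kubota, T. Takeishi, *Reconstructing the Bost–Connes semigroup actions from K-theory*, arXiv:1709.03281.

[L1] X. Li, *On K-theoretic invariants of semigroup C\*-algebras attached to number fields*, arXiv:1212.3199.

[L2] X. Li, *On K-theoretic invariants of semigroup C\*-algebras attached to number fields, Part II*, arXiv:1503.01708.

[L3] X. Li, *Semigroup C\*-algebras*, arXiv:1707.05940.

[LL] X. Li, W. Lück, *K-theory for ring C\*-algebras: the case of number fields with higher roots of unity*, J. Topol. Anal. 4 (2012).

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[P] R. Perlis, *On the equation $\zeta_K(s)=\zeta_{K'}(s)$*, J. Number Theory 9 (1977).

[Se] G. Segal, *Equivariant K-theory*, Publ. Math. IHÉS 34 (1968).

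[Tu] J.-L. Tu, *La conjecture de Baum–Connes pour les feuilletages moyennables*, K-Theory 17 (1999).
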